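\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\GK}{G_K^{\operatorname{un},\infty}}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
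\newtheorem{corollary}[theorem]{Corollary}

\title{Nonabelian Cohen--Lenstra moments over function fields of characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Boston and Wood found the moments of the Galois groups of maximal unramified pro-odd extensions of imaginary quadratic extensions of $\F_q(t)$, in the limit as $q\to\infty$ through odd prime powers. Liu and Willyard later found them for each large odd $q$. We find them for each large even $q$, for every target group of odd order, with a power saving error term. The result persists when the completion at infinity is prescribed. The quadratic extensions are now wildly ramified, and the main step is to show that moduli spaces of odd order covers of hyperelliptic curves of genus $g$ have the same cohomology in characteristics $2$ and $0$ in degrees up to about $g/14$.
\end{abstract}

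\maketitle

\section{Introduction}

Throughout the paper, $H$ is a finite group of odd order, $\sigma$ is an automorphism that inverts a set of generators of $H$, and $G=H\rtimes_\sigma C_2$. The heuristics of Cohen and Lenstra \cite{CL84} describe the $p$-class group of a random imaginary quadratic field for an odd prime $p$. Boston, Bush, and Hajir \cite{BBH17} extended them to the Galois group of the whole $p$-class tower. Boston and Wood \cite{BW17} showed that the resulting measure $\mu_{BBH}$ is characterized by its moments: for each $p$-group $H$, the expected number of $\sigma$-equivariant surjections onto $H$ is $1$. They then tested this prediction over function fields.

Call a separable quadratic extension $K/\F_q(t)$ \emph{imaginary} if it is ramified at $\infty$. Let $E_g$ be the set of such $K$ of genus $g$, or equivalently with discriminant of norm $q^{2g+2}$. Let $\GK$ be the Galois group of the maximal unramified extension of $K$ that splits completely at $\infty$. Conjugation by an inertia element at $\infty$ gives it an involution, also called $\sigma$. For a nonempty set $E\subset E_g$, put
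\[
M(E,H)=\frac{1}{\#E}\sum_{K\in E}|\Sur_\sigma(\GK,H)|,
\]
where $\Sur_\sigma$ denotes continuous equivariant surjections. Let $\delta_q^+$ and $\delta_q^-$ be the upper and lower limits of $M(E_g,H)$ as $g\to\infty$.

\begin{theorem}[{Boston--Wood, \cite[Theorem 1.5]{BW17}}]\label{T:BW}
Suppose that $\sigma$ fixes no nontrivial central element of $H$. Then $\delta_q^\pm\to1$ as $q\to\infty$ with $(q,2|H|)=1$ and $(q-1,|H|)=1$.
\end{theorem}

The proof rests on the homological stability theorem of Ellenberg, Venkatesh, and Westerland \cite{EVW16}. The role of the roots of unity, and of other groups in place of $H$ and $C_2$, was studied further in \cite{Woo19,LWZB24}. Landesman and Levy \cite{LL24,LL25} then computed the stable homology of Hurwitz spaces, which makes it possible to fix $q$. The closest result to ours is that of Liu and Willyard \cite[Theorem 1.1]{LW25}. Summed over their lifting invariants, it gives $\delta_q^+=\delta_q^-=|H_2(G,\Z)[q-1]|$ for all large $q$ prime to $2|H|$, with no condition on the center.

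These results concern tame covers, so for quadratic extensions they need $q$ to be odd. Boston and Wood point out the case of even $q$ at the end of their introduction. We treat that case for every $H$.

\begin{theorem}\label{T:main}
There are constants $\varepsilon>0$, $q_0$, and $g_0$, depending only on $H$, such that for every power $q\geq q_0$ of $2$ and every $g\geq g_0$,
\[
\Big|\,M(E_g,H)-|H_2(G,\Z)[q-1]|\,\Big|\leq q^{-\varepsilon g}.
\]
The same estimate holds with $E_g$ replaced by the set of $K\in E_g$ whose completion at $\infty$ is a given ramified separable quadratic extension of $\F_q((1/t))$ with discriminant exponent at most $g/30$.
\end{theorem}

For odd $q$ there are two possible completions at $\infty$, and \cite{BW17} treats each of them. For even $q$ there are infinitely many, and Theorem~\ref{T:main} is uniform in them.

The Sylow $2$-subgroups of $G$ are cyclic, so every prime dividing $|H_2(G,\Z)|$ divides $|H|$. Combining Theorem~\ref{T:main} with \cite{LW25} gives the following form of Theorem~\ref{T:BW}.

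\begin{corollary}\label{C:all}
For every prime power $q$ that is prime to $|H|$ and sufficiently large in terms of $H$, we have $\delta_q^+=\delta_q^-=|H_2(G,\Z)[q-1]|$. This equals $1$ when $(q-1,|H|)=1$.
\end{corollary}

We also obtain the Boston--Bush--Hajir distribution itself. For an odd prime $p$, let $G_K$ be the maximal pro-$p$ quotient of $\GK$, and let $Q_c$ denote the maximal quotient of $p$-class at most $c$.

\begin{corollary}\label{C:dist}
Fix $p$, $c$, and a finite $p$-group $P$. Let $g$ and $q$ tend to infinity in any manner, with $q$ a power of $2$ and $p\nmid q-1$. Then the proportion of $K\in E_g$ with $Q_c(G_K)\simeq P$ tends to $\mu_{BBH}(\{\Gamma\mid Q_c(\Gamma)\simeq P\})$.
\end{corollary}

In Section~\ref{S:trans} we express the moments as point counts on a smooth scheme $X$ that parametrizes $H$-covers of the curves $y^2+hy=f$. At odd primes, one compares the fibers of a Hurwitz scheme using a normal crossings compactification of the space of branch points \cite[Section 7]{EVW16}. That argument is unavailable at $2$. Indeed, Bergstr\"om's point counts \cite{Ber09} show that natural local systems on the hyperelliptic locus can have different cohomology in characteristic $2$. We show that for $X$ there is no difference in low degrees. The range does not depend on $H$.

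\begin{theorem}\label{T:comp}
For every odd prime $\ell$ and every $i<\lfloor g/14\rfloor-3$, there is a $\Gal(\bar\Q_2/\Q_2)$-equivariant isomorphism $H^i(X_{\bar\Q_2},\Q_\ell)\simeq H^i(X_{\bar\F_2},\Q_\ell)$.
\end{theorem}

The difference between the two sides comes from nearby cycles on the locus of singular curves. We do not show that these vanish, but that they cancel along each family of curves with a singularity of a given type. A $\Gm$-action on the family reduces this to a local statement at special curves. After a weighted blow-up, a second $\Gm$-action appears \'etale locally near those curves, and Richarz's theorem on hyperbolic localization \cite{Ric19} gives the cancellation. Sections~\ref{S:back} and~\ref{S:local} contain the tools, and Section~\ref{S:comp} contains this argument. In Section~\ref{S:count} we bring in the theorem of Landesman and Levy and count points. Corollary~\ref{C:dist} is proved in Section~\ref{S:dist}.

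We close with a remark on the hypotheses. One would like Corollary~\ref{C:all} for every $q$, and we do not achieve this. We need $q$ large because our bound for the unstable cohomology is exponential in $g$. We need $(q,|H|)=1$ because otherwise the covers do not form a finite \'etale scheme over the moduli of curves. For even $q$ this second condition is automatic.

\section{Moments as a point counting problem}\label{S:trans}

From now on $g\geq14$ and $\kappa=\lfloor g/14\rfloor$. We write $x$ for the coordinate $t$, and $k=\bar\F_2$.

Let $\hat S$ be the affine space over $\Z[1/|H|]$ of pairs $h=\sum_{i\leq g}h_ix^i$, $f=\sum_{i\leq 2g+1}f_ix^i$. Let $C\to\hat S$ be the double cover of $\P^1$ with charts
\[
y^2+h(x)y=f(x),\qquad w^2+h^*(z)w=f^*(z),
\]
where $z=1/x$, $w=z^{g+1}y$, $h^*=z^{g+1}h$, and $f^*=z^{2g+2}f$. The section $z=w=0$ is called $\infty$. It is fixed by the hyperelliptic involution $\iota$. The curve is smooth at $\infty$ exactly over the open set $S^\times$ where $f_{2g+1}$ is invertible. Let $S\subset S^\times$ be defined by $f_{2g+1}=1$. It is an affine space of dimension $d=3g+2$. Let $U\subset S$ be the locus of smooth curves. In characteristic $2$, the curve is singular above $\xi\in\A^1$ exactly when
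\begin{equation}\label{E:sing}
h(\xi)=0\quad\text{and}\quad f'(\xi)^2+h'(\xi)^2f(\xi)=0.
\end{equation}

The translations of $x$, the substitutions $y\mapsto y+r(x)$ with $\deg r\leq g$, and the scalings of $x$ and $y$ act on $\hat S$ and on the pointed curve $(C,\infty)$. If $\Gm$ scales $x$ and $y$ with weights $a$ and $b$, then it acts on $\hat S$ with weights
\begin{equation}\label{E:wt}
\operatorname{wt}(h_i)=b-ai,\qquad \operatorname{wt}(f_i)=2b-ai.
\end{equation}
The action with $(a,b)=(2,2g+1)$ preserves $S$ and contracts it to a point. The action with $(a,b)=(1,g+1)$ identifies $S^\times$ with $\Gm\times S$.

Over $\Z[1/|H|]$, pointed $H$-torsors on smooth pointed curves are parametrized by a finite \'etale cover $\cH\to\mathcal M_{g,1}$ with geometric fibers $\Hom(\pi_1,H)$ \cite[Expos\'es X and XIII]{SGA1}. Let $X$ be the open and closed subscheme of $\cH\times_{\mathcal M_{g,1}}U$ where the homomorphism is surjective and takes the action of $\iota$ to $\sigma$.

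Let $\rho\colon S\to J=\A^{2\kappa}$ record the coefficients $h_g,\dots,h_{g-\kappa+1}$ and $f_{2g},\dots,f_{2g-\kappa+1}$. We write $S_j$, $U_j$, and $X_j$ for the fibers over $j\in J$, and $d'=d-2\kappa$ for the dimension of $S_j$.

\begin{lemma}\label{L:trans}
Let $q$ be a power of $2$.
\begin{enumerate}
\item Taking function fields gives a map $U(\F_q)\to E_g$ whose fibers all have size $q^{g+1}/2$. The points of $X(\F_q)$ above a curve with function field $K$ correspond to the elements of $\Sur_\sigma(\GK,H)$.
\item Let $K_0/\F_q((z))$ be a ramified separable quadratic extension with discriminant exponent $2\nu$, where $3\nu\leq\kappa$. The points of $U(\F_q)$ with completion $K_0$ at $\infty$ form the union of the sets $U_j(\F_q)$ over a nonempty set of $j\in J(\F_q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{E:sing}, a point of $U(\F_q)$ has $h\neq0$, so its function field is in $E_g$. Conversely, for $K\in E_g$, Riemann--Roch gives a function $y$, regular away from $\infty$, with a pole of order $2g+1$. It is unique up to $y\mapsto uy+r(x)$ with $u\in\F_q^\times$ and $\deg r\leq g$. It satisfies an equation of our form, and exactly one $u$ makes $f$ monic. Two choices give the same equation exactly when they are Galois conjugate.

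The rational point $\infty$ splits $\pi_1(C)$ as $\pi_1(C_k,\infty)\rtimes\Gal(k/\F_q)$. The group $\GK$ is the quotient by the normal closure of the second factor, which is the largest quotient of $\pi_1(C_k,\infty)$ with trivial Frobenius action. The involution $\sigma$ is induced by $\iota$. This proves (1).

The completion at $\infty$ is defined by the Eisenstein polynomial $w^2+h^*w+f^*$. It has discriminant $h^{*2}$ and Artin--Schreier class $f^*/h^{*2}$. If $\ord_zh^*=\nu$, then $j$ determines this class modulo $z\F_q[[z]]$, and hence determines the completion. Finally, $K_0$ is defined by some Eisenstein polynomial with constant term $z+O(z^2)$, and truncating it gives a suitable $j$.
\end{proof}

\section{Background on nearby cycles}\label{S:back}

Fix an odd prime $\ell$. A \emph{complex} is a bounded constructible complex of $\Q_\ell$-sheaves, and all functors are derived. Let $R$ be the strict henselization of $\Z_2$. For a complex on a scheme over $\Z_2$ or $R$, we write $\Psi$ for the nearby cycles of its restriction to the generic fiber. The functor $\Psi$ commutes with smooth pullback and proper pushforward. We also use this for weighted projective stacks and weighted blow-ups, where proper base change holds by \cite{Ols05}.

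If $\Gm$ acts on an affine scheme $T$ of finite type, let $T^0$ be the fixed locus and $T^+$ the closed subscheme of points that have a limit as $\lambda\to0$. Let $p\colon T^+\to T^0$ be the limit map and $i\colon T^0\to T^+$ the inclusion.

\begin{theorem}[{Braden \cite{Bra03}; Richarz \cite[Theorem B and its Corollary]{Ric19}}]\label{T:hyp}
\leavevmode
\begin{enumerate}
\item If $T$ is over $k$ and $\cK$ is an equivariant complex on $T^+$, then $i^!\cK\simeq p_!\cK$.
\item If $T$ is over $\Z_2$ or $R$ and $\cK$ is an equivariant complex on $T$, then there is a natural Galois equivariant isomorphism $p_!((\Psi\cK)|_{T^+})\simeq\Psi(p_!(\cK|_{T^+}))$.
\end{enumerate}
\end{theorem}

Richarz uses torsion coefficients. The complexes to which we apply the theorem have equivariant $\Z_\ell$-models, so the statements follow by reduction modulo $\ell$.

Say that a complex $\cK$ on a variety has \emph{level at most $e$} if its $i$th cohomology sheaf has support of dimension at most $e-i$ for all $i$; that is, $\cK\in{}^pD^{\leq e}$. We use the following standard facts \cite[Section 4]{BBD82}.
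\begin{enumerate}
\item[(P1)] A sheaf on a variety of dimension $e$ has level at most $e$. Restriction, extension by zero, and $\Psi$ do not raise the level.
\item[(P2)] If $i$ is a closed immersion defined by $c$ equations, then $i^!$ raises the level by at most $c$.
\item[(P3)] If $\cK$ has level at most $e$, then $H^i_c(\cK)=0$ for $i>e+\dim\supp\cK$.
\end{enumerate}

Let $L$ be the pushforward of $\Q_\ell$ along $\cH\to\mathcal M_{g,1}$. We use the same letter for its pullbacks. Let $F$ be the extension by zero of $L$ from the locus of smooth curves to $\hat S$. Then $F$ and $\Psi F$ are equivariant for all the substitutions of Section~\ref{S:trans}.

\section{Covers of a degenerating curve}\label{S:local}

In this section we show that $L$, near a singular curve, is controlled by finitely many Taylor coefficients of the equation at the singular points. A \emph{local base} is the strict henselization of a smooth $R$-scheme at a $k$-point, and a \emph{germ} is a henselization at a $k$-point. Let $\cT$ be the pushforward of $\Q_\ell$ along the $|H|$th power map of $\Gm$, extended by zero to $\A^1$.

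\begin{lemma}\label{L:local}
Let $\theta\colon B\to Q$ be a local $R$-morphism of local bases, and let $\tau$ lie in the maximal ideal of $\O_B$. Let $C'\to B$ be a proper flat curve with a section. Assume that its generic fiber is smooth and geometrically connected of genus $g$, and that its closed fiber has finitely many singular points. Let $Y\to Q$ be a flat curve of finite type, not necessarily proper or connected, with a section and a smooth generic fiber. Suppose that at each singular point of the closed fiber, the germ of $C'$ is $B$-isomorphic either
\begin{enumerate}
\item[(a)] to a germ of $Y\times_QB$, compatibly with the sections, or
\item[(b)] to the germ of $uv=\tau$ at the origin, with the section avoiding this point.
\end{enumerate}
Let $F'$ be the extension by zero of $L$ from the open set $B^\circ\subset B$ where $C'$ is smooth. Then there is a complex $N$ on $Q$ such that $F'$ is a direct summand of $\theta^*N\otimes\tau^*\cT$ if (b) occurs, and of $\theta^*N$ if it does not.
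\end{lemma}

\begin{proof}
Put $m=|H|$. We assume that (b) occurs; otherwise omit $\tau$ from the argument. Apply Temkin's stable modification theorem \cite[Theorem 1.5 and Corollary 1.3]{Tem10}. It gives an alteration $\pi\colon\tilde Q\to Q$ with $\tilde Q$ normal, and a proper map $\tilde Y\to Y\times_Q\tilde Q$ that is an isomorphism over the smooth locus, such that $\tilde Y$ is a nodal curve whose section avoids the nodes.

After normalizing $\tilde Q$ in a finite extension of its function field, we may assume that each node is \'etale locally of the form $uv=a^m$. The ideal $(a)$ is determined by the node because $\tilde Q$ is normal. These roots therefore define a twisted curve with coarse space $\tilde Y$ and charts $[\{u'v'=a\}/\mu_m]$, in the sense of \cite{AV02,Ols07}.

Let $B'=B[\tau^{1/m}]$ and $\tilde B=B'\times_Q\tilde Q$. The nonsmooth locus of $C'$ is finite over $B$, so it is a disjoint union of local pieces, one for each singular point of the closed fiber. Over $\tilde B$, we glue in the twisted curve just constructed on an \'etale neighborhood of each piece of type (a). At each piece of type (b) we glue in $[\{u'v'=\tau^{1/m}\}/\mu_m]$. These modifications are isomorphisms away from the nonsmooth locus. The result is a proper pointed twisted curve over $\tilde B$, all of whose nodes have index $m$, and it agrees with $C'$ over $B^\circ$. Since $\tilde B$ is connected, all its fibers are connected of genus $g$.

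Such twisted curves form a smooth algebraic stack over $R$, in which the singular curves form a relative normal crossings divisor \cite{Ols07}. The generic points of this divisor have characteristic $0$, and the local monodromy there is the $m$th power of a Dehn twist. This acts trivially on $\Hom(\pi_1,H)$, because the $m$th power of the vanishing loop dies in $H$. By purity of the branch locus, $\cH$ extends to a finite \'etale cover of the whole stack. We obtain a finite \'etale cover of $\tilde B$.

The schemes $\tilde B$ and $\tilde Q$ are proper over henselian local schemes and have the same closed fiber. By proper base change for finite \'etale covers \cite[Tag 0A48]{Stacks}, our cover is pulled back from $\tilde Q$. Let $\tilde N$ be the corresponding local system on $\tilde Q$. Pushing forward from $\tilde B$ to $B$ gives
\[
L\otimes\theta^*\pi_*\Q_\ell\otimes\tau^*\cT\simeq\theta^*\pi_*\tilde N\otimes\tau^*\cT\quad\text{on }B^\circ.
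\]
Since $Q$ is regular, the trace makes $\Q_\ell$ a summand of $\pi_*\Q_\ell$. It is also a summand of $\cT|_{\Gm}$. So $L$ is a summand of the left side. Finally, $B^\circ=\theta^{-1}(Q^\circ)\cap\{\tau\neq0\}$, where $Q^\circ$ is the open set over which the germs of $Y$ used in (a) are smooth. We take $N$ to be the extension by zero of $(\pi_*\tilde N)|_{Q^\circ}$.
\end{proof}

All the objects in this proof are of finite presentation, so the conclusion also holds on suitable \'etale neighborhoods. The next lemma is a relative form of Tougeron's finite determinacy argument \cite{Tou68}.

\begin{lemma}\label{L:det}
Let $B$ be a local base and $\Phi\in\O_B[x,y]$. Let $P$ be an isolated singular point of the closed fiber of $\Phi=0$, and let $l_P$ be the length of $k[x,y]_P/(\Phi,\Phi_x,\Phi_y)$. There is a monic $D_P\in\O_B[x]$, reducing to $(x-x(P))^{l_P}$, with the following property. For every $\gamma\in\O_B[x,y]$ that vanishes at $P$, the germs at $P$ of $\Phi=0$ and $\Phi+\gamma D_P^2=0$ are $B$-isomorphic, by an isomorphism that is the identity modulo $\gamma$.
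\end{lemma}

\begin{proof}
Let $\O$ be the henselization of $\O_B[x,y]$ at $P$, and write $\Phi_1=\Phi_x$ and $\Phi_2=\Phi_y$. The $\O_B$-module $\O/(\Phi,\Phi_1,\Phi_2)$ is finite and is generated by $l_P$ elements. The Cayley--Hamilton theorem for multiplication by $x$ gives $D_P\in(\Phi,\Phi_1,\Phi_2)$ with the stated reduction. Thus, up to a unit, $\Phi+\gamma D_P^2$ equals $\Phi+\sum a_{ij}\Phi_i\Phi_j$ with $a_{ij}\in\gamma\O$. Taylor expansion gives
\[
\Phi\Big(x+\sum_jt_{1j}\Phi_j,\ y+\sum_jt_{2j}\Phi_j\Big)=\Phi+\sum_{i,j}\big(t_{ij}+b_{ij}(t)\big)\Phi_i\Phi_j,
\]
where the polynomials $b_{ij}$ have no terms of degree less than $2$. By Hensel's lemma, the system $t_{ij}+b_{ij}(t)=a_{ij}$ has a solution in $\gamma\O$. The resulting substitution is the identity modulo the square of the maximal ideal, so it is an automorphism of $\O$.
\end{proof}

\section{Comparing characteristic $2$ with characteristic $0$}\label{S:comp}

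\subsection{The singular curves}

Let $(h,f)\in S^\times(k)$ and $\xi\in k$. Define the \emph{type} $n_\xi$ to be the largest $n\geq0$ such that
\begin{equation}\label{E:type}
\ord_\xi h\geq n/2\quad\text{and}\quad\ord_\xi(f+r^2+hr)\geq n\quad\text{for some }r\in k[x].
\end{equation}
We have $n_\xi\leq2g+1$; when $h=0$ this follows by differentiating. Suppose that \eqref{E:type} holds with $\xi=0$ and $r=0$. Then the other solutions $r$ are the multiples of $x^{\lceil n/2\rceil}$. It follows that $n_0=n$ exactly when
\begin{equation}\label{E:nondeg}
f_n\neq0\quad(n\text{ odd}),\qquad h_{n/2}\neq0\quad(n\text{ even}).
\end{equation}
In that case the substitution $y=x^{\lfloor n/2\rfloor}y_1$ produces a curve that is smooth above $x=0$. So the curve is singular above $\xi$ exactly when $n_\xi\geq2$, and its $\delta$-invariant there is $\lfloor n_\xi/2\rfloor$. Put
\[
\fd_{h,f}=\prod_\xi(x-\xi)^{\lfloor n_\xi/2\rfloor},\qquad \Sigma_\delta=\{(h,f)\in S^\times_k\mid\deg\fd_{h,f}=\delta\}.
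\]

\begin{lemma}\label{L:strata}
The function $\deg\fd_{h,f}$ is upper semicontinuous on $S^\times_k$. After a finite bijective base change, the coefficients of $\fd_{h,f}$ are regular functions on $\Sigma_\delta$.
\end{lemma}

\begin{proof}
A monic polynomial $\fd$ of degree $\delta$ divides $\fd_{h,f}$ exactly when $\fd\mid h$ and $\fd^2\mid f+r^2+hr$ for some $r$ of degree less than $\delta$. This $r$ is unique. It is therefore enough to show that the affine scheme of tuples $(h,f,\fd,r)$ is proper over $S_k^\times$.

We use the valuative criterion. By \eqref{E:sing}, the roots of $\fd$ are roots of $f'^2+h'^2f$, whose leading coefficient $f_{2g+1}^2$ is a unit. So $\fd$ is integral. If $r$ were not integral, then scaling it to be primitive and reducing would give $\bar\fd^2\mid\bar r^2$ with $\bar r\neq0$. This contradicts $\deg r<\delta$.
\end{proof}

For $\Omega\subset\P^1$, call $(h,f)\in\hat S(k)$ \emph{good on $\Omega$} if $h\neq0$ and $\sum\ord_\xi h\leq\kappa$, where the sum is over the $\xi\in\Omega$ above which the curve is singular. Here $\ord_\infty h$ means $\ord_zh^*$. The $y$-derivative of the equation is $h$, so the lengths in Lemma~\ref{L:det} satisfy $l_P\leq2\ord_{x(P)}h$. Hence a good pair has $\sum l_P\leq2\kappa$ over the singular points above $\Omega$.

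\begin{lemma}\label{L:bad}
Let $W\subset\hat S_k$ be an affine subspace obtained by fixing all $h_i$ and $f_i$ with $i\leq10\kappa$, and let $\Omega=\P^1\setminus\{0\}$. Alternatively, let $W=S_j$ with $j\in J(k)$, and let $\Omega=\A^1$. In either case, the pairs that are not good on $\Omega$ have codimension at least $\kappa$ in $W$.
\end{lemma}

\begin{proof}
At least $4\kappa$ consecutive coefficients of each of $h$ and $f$ are free on $W$. This handles $h=0$. Any other pair that is not good admits an effective divisor of degree $\kappa$ on $\Omega$ along which $h$ vanishes, and above whose support the curve is singular. Fix such a divisor, with $r$ finite points in its support.

The vanishing of $h$ imposes $\kappa$ independent conditions, or $\kappa-1$ if the support contains $\infty$. The values $f(\xi)$ and $f'(\xi)$ at the finite points are independent on $W$, and in the first case they are also independent of $f_{2g+1}$. So for each $h$, \eqref{E:sing} imposes $r$ conditions on $f$, and a singularity at $\infty$ imposes the further condition $f_{2g+1}=0$. This gives $\kappa+r$ conditions, and the divisor moves in an $r$-dimensional family.
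\end{proof}

\subsection{Cancellation at one singular point}

Fix $\delta$ and $2\leq n\leq 2g+1$. Use the weights \eqref{E:wt} with $(a,b)=(2,n)$ if $n$ is odd, and with $(a,b)=(1,n/2)$ if $n$ is even. Write $\hat S_R=S^+\times S^0\times S^-$ according to the signs of the weights. For a vector $u$ of coordinates, $\tau\cdot u$ denotes the result of multiplying each coordinate of weight $w$ by $\tau^{|w|}$.

Let $A\subset S^0$ be the open set defined by \eqref{E:nondeg}, and let $V=\{0\}\times A\times S^-$. Every curve in $V$ is singular at $x=y=0$, so $F$ vanishes on $V$. We have
\[
\dim V_k=d+1-n-\lceil n/2\rceil.
\]
Let $Z=V_k\cap\Sigma_\delta$, and let $\cK$ be the extension by zero of $(\Psi F)|_Z$ to $V_k$.

Now suppose that $n\leq2\kappa$. Write $S^-=E\times E'$, where $E$ has the coordinates of weight at least $-4an$. Thus $E'$ has coordinates $h_i$ for $i>9n/2$ and $f_i$ for $i>5n$. We denote points of $S^+\times A\times E\times E'$ by $(s,c,e,e')$. Let $i\colon V_0\to V$ be the inclusion of the locus $e=0$.

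\begin{proposition}\label{P:key}
Suppose that $n\leq2\kappa$. Then $i^!\cK$ vanishes at every $k$-point $(0,c_0,0,e_0')$ of $V_0$ that is good on $\P^1\setminus\{0\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: blowing up the base.} Consider the map
\[
\beta\colon(S^+\setminus0)\times\A^1\times V\to S^+\times V,\qquad(s,\tau,c,e,e')\mapsto(\tau\cdot s,c,e,e').
\]
The quotient of the source by the action $(s,\tau)\mapsto(\lambda\cdot s,\lambda^{-1}\tau)$ is the stack-theoretic weighted blow-up of $S^+\times V$ along $V$. It is proper over $S^+\times V$ and is an isomorphism away from $V$. Since $F$ vanishes on $V$, it is the pushforward of its pullback to the blow-up.

Restrict $\Psi\beta^*F$ to $(S^+_k\setminus0)\times\{0\}\times Z$, and let $\tilde\cK$ be its extension by zero to the locus $\tau=0$. By proper base change, $\cK$ is the pushforward of $\tilde\cK$ from $[(S^+_k\setminus0)/\Gm]\times V_k$, and this pushforward commutes with $i^!$. So it suffices to show that $i^!\tilde\cK$ vanishes at $(s_0,0,c_0,0,e_0')$ for each nonzero $s_0\in S^+(k)$. Let $B$ be the strict henselization of the source of $\beta$ at this point.

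\emph{Step 2: blowing up the curve.} Over $B$ we have the two pairs
\[
M=(\tau\cdot s,c,e,e'),\qquad T=(s,c,\tau\cdot e,\tau\cdot e').
\]
As in the usual local stable reduction of a plane singularity (see \cite{Has00}), we blow up the curve $C_M$ along $x=y=\tau=0$ with weights $(a,b,1)$. Explicitly, put $x=u^ax_1$, $y=u^by_1$, $\tau=uv$, and $(h^\sharp,f^\sharp)=(v\cdot s,c,u\cdot e,u\cdot e')$. We replace the affine chart of $C_M$ by the quotient of
\[
\{(x_1,y_1,u,v)\mid uv=\tau,\ \ y_1^2+h^\sharp(x_1)y_1=f^\sharp(x_1),\ \ (x_1,y_1,v)\neq0\}
\]
by $\Gm$ acting with weights $(a,b,-1,1)$.

On the locus $u=v=0$ only the terms of weight zero survive. There $x_1\neq0$, and also $y_1\neq0$ if $n$ is odd, so the action is free. By \eqref{E:nondeg}, the $x_1$-derivative (for $n$ odd) or the $y_1$-derivative (for $n$ even) of the equation is nonzero on this locus in the closed fiber. So the quotient is \'etale over $uv=\tau$ there.

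We obtain a proper flat pointed curve $C'\to B$ that agrees with $C_M$ where $\tau\neq0$. The chart $v\neq0$ is the affine curve of the pair $T$. The closed fiber has three kinds of singular points:
\begin{itemize}
\item the nodes at $u=v=0$, with local equation $uv=\tau$;
\item the singular points of the affine curve of $T$;
\item the singular points of $C_M$ above $\P^1\setminus\{0\}$.
\end{itemize}
The sheaf $F'$ attached to $C'$ in Lemma~\ref{L:local} is $\beta^*F$.

\emph{Step 3: changing coordinates.} At the closed point, $T=(s_0,c_0,0,0)$. The lengths $l_P$ for this affine curve $\Phi=0$ have sum at most $2n$. Indeed, for $n$ odd the weighted leading forms of $\Phi$ and $\Phi_x$ are $y^2+f_nx^n$ and $f_nx^{n-1}$, and for $n$ even $\Phi_y=h$ has degree $n/2$.

Let $D$ be the product of the polynomials $D_P$ of Lemma~\ref{L:det} for these points. The two polynomials that make up $\tau\cdot e'$ have coefficients divisible by $\tau^{4an+1}$. Replace them by their remainders modulo $D^2$. By Lemma~\ref{L:det}, this does not change the germs at the singular points. The remainders have degree less than $4n$, so they involve no coordinate of $E'$, and their coefficients are still divisible by $\tau^{4an+1}$. The new pair is therefore
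\[
T^\flat=(\tilde s,\tilde c,\tau\cdot\tilde e,0),\qquad\text{with }(\tilde s,\tilde c,\tilde e)\equiv(s,c,e)\pmod\tau.
\]

Next let $\Delta(x)$ be the product of the $D_P$ for the singular points of $C_M$ above $\P^1\setminus\{0\}$. At $\infty$ we apply Lemma~\ref{L:det} in the chart $(z,w)$ and use the factor $x^{l_P}D_P(1/x)$. Then $\Delta(0)$ is a unit, and $\Delta$ comes from a binary form of degree at most $2\kappa$. Lift $c_0$ to $R$. We can choose polynomials $\alpha_1$ and $\alpha_2$ of degrees at most $9n/2$ and $5n$, with coefficients in the ideal $I=(\tau,c-c_0,e)$, so that
\[
M^\flat:=M-\Delta^2(\alpha_1,\alpha_2)=(0,c_0,0,\tilde e'),\qquad\text{with }\tilde e'\equiv e'\pmod I.
\]
Because $4\kappa+5n\leq g$, this pair lies in $\hat S$, and the change in the equation at $\infty$ is divisible by $zD_P^2$ when $\infty$ is singular. By Lemma~\ref{L:det}, the curves of $M$ and $M^\flat$ have isomorphic germs at these singular points, compatibly with the sections.

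The congruences show that $(\tilde s,\tau,\tilde c,\tilde e,\tilde e')$ is another system of coordinates on $B$. The subschemes $\{\tau=0\}$ and $\{\tau=e=0\}$ have the same equations in the new coordinates. Let $Q$ be the strict henselization of $S^+\times A\times E\times E'$ at $(s_0,c_0,0,e_0')$, and define
\[
\theta=(\tilde s,\tilde c,\tau\cdot\tilde e,\tilde e')\colon B\to Q.
\]
Let $Y\to Q$ be the disjoint union of the affine curve of $(s,c,e,0)$ and the part of the curve of $(0,c_0,0,e')$ above $\P^1\setminus\{0\}$, with section $\infty$. Its generic fiber is smooth, since the generic point has characteristic $0$ and $f_0$, respectively $f_{2g+1}$, is a free parameter. By Lemma~\ref{L:local}, $\beta^*F$ is a summand on $B$ of a complex
\[
N_1=\theta^*N\otimes\tau^*\cT.
\]

\emph{Step 4: a local $\Gm$-action.} The complex $N$ is defined on an affine \'etale neighborhood $Q_1$ of $(s_0,c_0,0,e_0')$. Let $B_1$ be the pullback of $Q_1$ along the polynomial map $(\tilde s,\tau,\tilde c,\tilde e,\tilde e')\mapsto(\tilde s,\tilde c,\tau\cdot\tilde e,\tilde e')$. Then $B$ is a strict henselization of $B_1$. The polynomial map is invariant under
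\[
(\tau,\tilde e)\mapsto(\lambda^{-|H|}\tau,\ \lambda^{|H|}\cdot\tilde e),
\]
so this action lifts to $B_1$, and $N_1$ is equivariant. We have $B_1^+=\{\tau=0\}$ and $B_1^0=\{\tau=\tilde e=0\}$. Since $N_1$ vanishes on $B_1^+$, Theorem~\ref{T:hyp}(2) gives
\begin{equation}\label{E:van}
p_!((\Psi N_1)|_{B_1^+})=0.
\end{equation}

On the locus $\tau=0$ in $B_k$, the substitution $y=x^{\lfloor n/2\rfloor}y_1$ resolves $C_M$ near $x=0$ in the whole family. So the $\delta$-invariant at $x=0$ is constant, and no other singular point specializes to $x=0$. Membership in $Z$ thus depends only on the $\delta$-invariants above $\P^1\setminus\{0\}$ and on smoothness at $\infty$. By Step 3 these depend only on $\tilde e'$. After shrinking $Q_1$, the preimage of $Z$ therefore agrees on $B$ with $p^{-1}(Z_1)$ for a locally closed $Z_1\subset(B_1^0)_k$.

Let $\cK_1$ be the extension by zero of $(\Psi N_1)|_{p^{-1}(Z_1)}$ to $(B_1^+)_k$. It is equivariant, and $p_!\cK_1=0$ by \eqref{E:van} and the projection formula. So $i^!\cK_1=0$ by Theorem~\ref{T:hyp}(1). Near our point $\tilde\cK$ is a summand of $\cK_1$, which completes the proof.
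\end{proof}

\begin{corollary}\label{C:Z}
We have $H_c^i(Z,\Psi F)=0$ for $i>d+1+\dim V_k$. If $n\leq2\kappa$, this holds for $i>d+1+\dim V_k-\kappa$.
\end{corollary}

\begin{proof}
By (P1), $\cK$ has level at most $d+1$, and (P3) gives the first statement. For the second, $\cK$ is equivariant for the action that contracts $V$ and $V_0$ to $A$. By Theorem~\ref{T:hyp}(1), the compactly supported pushforwards of $\cK$ and of $i^!\cK$ to $A_k$ both equal the $!$-restriction of $\cK$ to $A_k$. Hence $H_c^*(Z,\Psi F)=H_c^*(V_{0,k},i^!\cK)$.

By (P2), $i^!\cK$ has level at most $d+1+\dim E_k$. By Proposition~\ref{P:key} and Lemma~\ref{L:bad}, its support has dimension at most $\dim V_k-\dim E_k-\kappa$. Now apply (P3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:comp}]
Let $\delta\geq1$, and make the base change of Lemma~\ref{L:strata}, which does not affect cohomology. The scheme $\Sigma'$ of triples $(h,f,\xi)$ with $\fd_{h,f}(\xi)=0$ is finite and flat of degree $\delta$ over $\Sigma_\delta$. By the trace, $H_c^*(\Sigma_\delta,\Psi F)$ is a summand of $H_c^*(\Sigma',\Psi F)$.

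The type $n_\xi$ is upper semicontinuous on $\Sigma'$. Indeed, $n_\xi\geq2j$ means that $(x-\xi)^j\mid\fd_{h,f}$, and $n_\xi\geq2j+1$ means that also $(x-\xi)^{j+1}\mid h$. A point with $n_\xi=n$ is carried into $Z$ by translating $\xi$ to $0$ and substituting $y\mapsto y+r$, for a unique $r$ of degree less than $\lceil n/2\rceil$. By \eqref{E:type}, each coefficient of $r$ is the square root of a polynomial in the earlier ones and the coefficients of the translated pair. So the stratum $n_\xi=n$ is universally homeomorphic to $\A^{1+\lceil n/2\rceil}\times Z$. By equivariance, $\Psi F$ is pulled back from $Z$.

By Corollary~\ref{C:Z}, the compactly supported cohomology of this stratum vanishes in degrees above
\[
2+2\lceil n/2\rceil+d+1+\dim V_k=2d+4-\lfloor n/2\rfloor,
\]
and this bound improves by $\kappa$ if $n\leq2\kappa$. In all cases it vanishes above $2d+4-\kappa$. Summing over $n$ and $\delta$, and removing the factor $\Gm$ from $S^\times=\Gm\times S$, we find that
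\[
H_c^i(S_k\setminus U_k,\Psi F)=0\quad\text{for }i>2d+2-\kappa.
\]

On $U_k$ we have $\Psi F=L$. Since $\Gm$ contracts $S$ to a point, Theorem~\ref{T:hyp}(2) gives $H_c^i(S_k,\Psi F)\simeq H_c^i(U_{\bar\Q_2},L)$. So the natural Galois equivariant map
\[
H_c^i(U_k,L)\to H_c^i(U_{\bar\Q_2},L)
\]
is an isomorphism for $i>2d+3-\kappa$. The same holds for the summand of $L$ defined by $X$. The theorem follows by Poincar\'e duality.
\end{proof}

\subsection{Prescribing the curve at infinity}

\begin{proposition}\label{P:jets}
Let $q$ be a power of $2$ and $j\in J(\F_q)$. For $i<\kappa-1$ there is a Frobenius equivariant isomorphism $H^i(X_{j,k},\Q_\ell)\simeq H^i(X_k,\Q_\ell)$.
\end{proposition}

\begin{proof}
Let $B$ be the strict henselization of $S_R$ at a $k$-point that is good on $\A^1$, and let $j_0\in J(R)$ lift its image. Let $\Delta$ be the product of the polynomials $D_P$ at its singular points. It is monic of degree at most $2\kappa$. As $5\kappa\leq g$, we can move the universal pair into $S_{j_0}$ by subtracting multiples of $\Delta^2$ whose coefficients vanish on $S_{j_0}$. This gives a retraction $\theta$ from $B$ to the germ of $S_{j_0}$, and $(\rho,\theta)$ identifies $B$ with a germ of $J\times S_{j_0}$. By Lemmas~\ref{L:det} and~\ref{L:local}, $F$ is a summand of a pullback along $\theta$. So $F$ is universally locally acyclic over $J$ near every good point.

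Now work over $k$ and write $S=J\times S_0$, with the contracting action of $\Gm$. Let $\bar S_0=[((\A^1\times S_0)\setminus0)/\Gm]$, where the coordinate $\lambda$ on $\A^1$ has weight $1$. Then $S$ is the open subset $\lambda\neq0$ of the proper $J$-stack $J\times\bar S_0$. On the atlas, the extension by zero of $F$ is the pullback of $F$ along $(j,\lambda,s)\mapsto(\lambda\cdot j,s)$, tensored with the extension by zero of $\Q_\ell$ from $\lambda\neq0$. The product structure above shows that it is universally locally acyclic over $J$ wherever $(\lambda\cdot j,s)$ is good.

By Lemma~\ref{L:bad}, the remaining locus has dimension at most $d'-\kappa$ in each fiber over $J$. The vanishing cycles along any trait in $J$ are supported there and have level at most $d'$. By (P3), all specialization maps of $R^r\rho_!F$ are isomorphisms for $r>2d'-\kappa+1$. These sheaves are therefore lisse. They are equivariant for a contracting action on $J$, so they are geometrically constant. The Leray spectral sequence now gives
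\[
H_c^r(U_{j,k},L)\simeq H_c^{r+4\kappa}(U_k,L)(2\kappa)\quad\text{for }r>2d'-\kappa+1.
\]
We pass to the summand defined by $X$ and dualize.
\end{proof}

\section{Counting $\F_q$ points}\label{S:count}

\subsection{Properties of the Hurwitz space in characteristic $0$}

Let $n=2g+1$, and let $\mathfrak c$ be the set of involutions in $G$. It is a single conjugacy class, and it generates $G$. Let $\CHur_n$ be the covering space of the configuration space $\Conf_n(\C)$ whose fiber is the set of tuples in $\mathfrak c^n$ that generate $G$, with the usual braid action.

Over $\Q$, completing the square identifies $U$ with $\A^{g+1}\times\Conf_n$, and $X$ is pulled back from $\Conf_n$. An equivariant surjection $\pi_1(C,\infty)\to H$ is the same as a surjection from the orbifold group $\pi_1(C,\infty)\rtimes\langle\iota\rangle$ to $G$, over $C_2$, that takes $\iota$ to $\sigma$. So $X(\C)$ is homotopy equivalent to the union of the components of $\CHur_n$ on which the product of the tuple is $\sigma$.

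\begin{theorem}[Landesman--Levy; Ellenberg--Venkatesh--Westerland and Wood]\label{T:char0}
\leavevmode
\begin{enumerate}
\item There are constants $I_1,I_2$, depending only on $G$, such that for $n>I_1i+I_2$, each component of $\CHur_n$ maps to $\Conf_n(\C)$ by an isomorphism on $H_i(-,\Q)$.
\item For $g$ large in terms of $G$, the components of $X_{\bar\Q}$ are in bijection with $H_2(G,\Z)$. An element of $\Gal(\bar\Q/\Q)$ with cyclotomic character $\chi$ fixes exactly those that correspond to elements killed by $\chi-1$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 1.4.2]{LL25}. Part (2) is the classification of components by the lifting invariant, together with its Galois action \cite[Theorems 3.1 and 5.3]{Woo21}; compare \cite[Section 6]{BW17}. To translate, note that $H_2(G,\Z)$ has odd order. So it equals the reduced multiplier $H_2(G,\mathfrak c)$, and each involution has a unique lift of order $2$ to a Schur cover. The invariant of a tuple with product $\sigma$ is the product of these lifts. It has the form $\tilde\sigma\zeta$ with $\zeta\in H_2(G,\Z)$, and the Galois group acts on $\zeta$ through $\chi^{\pm1}$.

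\subsection{The number of Frobenius eigenvalues}

Theorem~\ref{T:comp} says nothing about the other cohomology groups, so we need a separate bound in characteristic $2$. Put $\Pi(T)=\prod_{i=1}^{2|H|}(T^i-1)$.

\begin{lemma}\label{L:eig}
There is a constant $C_H$ such that for every power $q$ of $2$ and every $j\in J(\F_q)$, the sequence $\Pi(q^r)\,\#X_j(\F_{q^r})$, $r\geq1$, is a sum of at most $C_H^g$ sequences of the form $\pm\alpha^r$.
\end{lemma}

\begin{proof}
Bombieri \cite{Bom78} showed that for a subscheme of $\A^N$ defined by $N'$ equations of degree at most $e$, the point counts are a sum of at most $(4e+9)^{N+N'}$ such sequences. We reduce to this with $N,N'=O(g)$ and $e=O(1)$, where the implied constants depend only on $H$.

By M\"obius inversion over the $\sigma$-stable subgroups of $H$, we may count all equivariant homomorphisms instead of surjections. These correspond to pointed $H$-torsors $Y\to C$ with an extension of the action to $G$, such that $\sigma$ lifts $\iota$ and fixes the marked point. The pushforward of $\O_Y$ to $\P^1$ is a vector bundle $\cA=\bigoplus\O(-a_i)$ of rank $2|H|$. We have $a_i\geq0$ because $Y$ is reduced. Duality gives $\cA^\vee\simeq\cA(g+1)$, so $a_i\leq g+1$. There are thus at most $(g+2)^{2|H|}$ possibilities for $\cA$.

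Fix $\cA$, and let $W_\cA$ parametrize the following data:
\begin{itemize}
\item a pair $(h,f)\in S_j$;
\item a commutative algebra structure on $\cA$, with an action of $G$;
\item an $H$-invariant $y\in H^0(\cA(g+1))$ with $y^2+hy=f$ and $\sigma y=y+h$;
\item a $\sigma$-invariant algebra homomorphism from the fiber $\cA|_\infty$ to the ground field.
\end{itemize}
These are described by $O(g)$ equations of bounded degree in $O(g)$ variables. We also impose three open conditions: the curve $C$ is smooth, the map $(1,y)\colon\O\oplus\O(-g-1)\to\cA$ is injective on every fiber, and the map $\cA\otimes\cA\to\prod_{\gamma\in H}\cA$, $u\otimes v\mapsto(u\,\gamma(v))_\gamma$, is surjective. The last two say that $\operatorname{Spec}\cA$ is an $H$-torsor over $C$. Pointed torsors have no automorphisms. So the number of covers with bundle $\cA$ is $\#W_\cA(\F_{q^r})/\#\Aut(\cA)(\F_{q^r})$. The denominator is a power of $q^r$ times the value at $q^r$ of a monic divisor of $\Pi$.

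By \eqref{E:sing} and by taking minors, each open condition says that boundedly many binary forms $P_1,\dots,P_l$ in $x_0,x_1$ have no common zero. Their coefficients have bounded degree in our variables. After multiplying the forms by powers of $x_0$ and of $x_1$, we may assume that they have a common degree $e_0=O(g)$. Adjoin forms $u_i,v_i$ of degree $e_0-1$ with
\[
\sum u_iP_i=x_0^{2e_0-1},\qquad\sum v_iP_i=x_1^{2e_0-1}.
\]
If the $P_i$ have a common zero, there is no solution. Otherwise two general linear combinations of them are coprime, so $(u_i)\mapsto\sum u_iP_i$ is onto the forms of degree $2e_0-1$. The solutions then form an affine space of dimension $2(l-2)e_0$. So we can replace the open conditions by $O(g)$ equations of bounded degree, at the cost of multiplying the count by a fixed power of $q^r$. Bombieri's bound now applies.
\end{proof}

\subsection{The moments}

\begin{theorem}\label{T:count}
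There are $\varepsilon_1>0$ and $C_1$, depending only on $H$, such that for all large $g$, every power $q$ of $2$, and every $j\in J(\F_q)$,
\[
\Big|\,\#X_j(\F_q)-|H_2(G,\Z)[q-1]|\,(q^{d'}-q^{d'-1})\,\Big|\leq C_1^g\,q^{d'-\varepsilon_1g}.
\]
\end{theorem}

\begin{proof}
The cohomology of $\Conf_n$ over $\bar\Q$ is $\Q_\ell$ in degree $0$, $\Q_\ell(-1)$ in degree $1$, and zero in higher degrees. Let $P$ be the permutation representation on the components of $X_{\bar\Q}$. Combine Theorem~\ref{T:char0}(1), Theorem~\ref{T:comp}, and Proposition~\ref{P:jets}. For some $\varepsilon_1>0$ and all large $g$, they show that $H^i(X_{j,k},\Q_\ell)$ is $P$ for $i=0$, is $P(-1)$ for $i=1$, and vanishes for $2\leq i<2\varepsilon_1g$.

A lift of the $q^r$-power Frobenius to $\Gal(\bar\Q_2/\Q_2)$ has cyclotomic character congruent to $q^r$ modulo every odd integer. By Theorem~\ref{T:char0}(2), its trace on $P$ is $|H_2(G,\Z)[q^r-1]|$. The trace formula, Poincar\'e duality, and Deligne's bound on weights \cite{Del80} show that
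\[
a_r:=\#X_j(\F_{q^r})-|H_2(G,\Z)[q^r-1]|\,(q^{rd'}-q^{r(d'-1)})
\]
is a sum of sequences $\pm\alpha^r$ with $|\alpha|\leq q^{d'-\varepsilon_1g}$. Hence $\Pi(q^r)a_r$ is such a sum with $|\alpha|\leq q^{\deg\Pi+d'-\varepsilon_1g}$.

The subtracted term is a sum of $2\dim P$ sequences of this form. Sequences $\alpha^r$ with distinct nonzero $\alpha$ are linearly independent. So by Lemma~\ref{L:eig}, after cancellation $\Pi(q^r)a_r$ has $O_H(C_H^g)$ terms. Take $r=1$ and use $\Pi(q)\geq2^{-2|H|}q^{\deg\Pi}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Apply Theorem~\ref{T:count} to $H$, and to the trivial group, for which $X=U$. If $q$ and $g$ are large in terms of $H$, then each $U_j(\F_q)$ is nonempty and
\[
\left|\frac{\#X_j(\F_q)}{\#U_j(\F_q)}-|H_2(G,\Z)[q-1]|\right|\leq q^{-\varepsilon g},
\]
with $\varepsilon>0$ depending only on $H$. For large $g$, the inequality $2\nu\leq g/30$ implies $3\nu\leq\kappa$. So by Lemma~\ref{L:trans}, each average in Theorem~\ref{T:main} is a weighted mean of these ratios.
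\end{proof}

\section{From moments to the distribution}\label{S:dist}

\begin{proof}[Proof of Corollary~\ref{C:dist}]
Since $p\nmid q-1$, the group $G_K$ is a Schur $\sigma$-group \cite[Section 3]{BW17}. So $Q_c(G_K)$ lies in the countable set $\mathcal S$ of quotients $Q_c(\Gamma)$ of Schur $\sigma$-groups $\Gamma$. Along any sequence of $(g,q)$ as in the statement, Theorem~\ref{T:main} gives $M(E_g,H)\to1$ for every $p$-group $H$ with a generator-inverting automorphism.

The case $H=\Z/p\Z$ bounds the average of $p^{d(G_K)}$, where $d(G_K)$ is the generator rank. Only finitely many groups in $\mathcal S$ have a given rank, so the distributions of $Q_c(G_K)$ are tight. Moreover,
\[
|\Sur_\sigma(G_K,H)|^2\leq\sum_{H'}|\Sur_\sigma(G_K,H')|,
\]
where $H'$ runs over the $\sigma$-stable subgroups of $H\times H$ on which $\sigma$ is generator-inverting. So the functions $|\Sur_\sigma(G_K,H)|$ are uniformly integrable. Every subsequential limit of the distributions is therefore a probability measure on $\mathcal S$ whose $H$-moment is $1$ for all $H\in\mathcal S$. The proof of \cite[Theorem 4.9]{BW17} shows that the only such measure is the image of $\mu_{BBH}$.
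\end{proof}

\end{document}
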